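\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\Ring{\mathcal{R}}
\newcommand\He{\mathcal{H}}
\newcommand\C{\mathcal{C}}
\newcommand\D{\mathcal{D}}
\newcommand\I{\mathcal{I}}
\newcommand\x{\mathbf{x}}
\newcommand\y{\mathbf{y}}
\newcommand\m{\mathbf{m}}
\newcommand\s{\mathbf{s}}
\newcommand\rs{\mathbf{r}}
\newcommand\ws{\mathbf{w}}
\newcommand\zs{\mathbf{z}}
\newcommand\os{\mathbf{o}}
\newcommand\mer{\mathfrak{m}}
\newcommand\lon{\mathfrak{l}}
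\newcommand\ux{\mathfrak{u}}
\newcommand\alphas{\boldsymbol{\alpha}}
\newcommand\betas{\boldsymbol{\beta}}
\newcommand\etas{\boldsymbol{\eta}}
\newcommand\CFm{\mathbf{CF}^-}
\newcommand\HFm{\mathbf{HF}^-}
\newcommand\spc{\operatorname{Spin}^c}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Heegaard Floer homology over $\Z$ and rational surgeries on links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a link in a closed, oriented three-manifold, with a rational surgery slope on each component. We express the Heegaard Floer homology of the surgered manifold, with coefficients in $\Z$ or in any twisted coefficient module, through the Floer complexes of the link and its sublinks. This lifts to the integers the link surgery formula of Manolescu and Ozsv\'ath, together with its later extensions to essential links and to rational slopes, all of which were known modulo two. The signs in the formula are fixed by the associativity of triangle maps, and the quadrilateral counts needed in the proof are forced by the $A_\infty$ relations.
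\end{abstract}

\maketitle

\section{Introduction}

Heegaard Floer homology, due to Ozsv\'ath and Szab\'o \cite{HolDisk,HolDiskTwo}, assigns to a closed, oriented three-manifold a package of modules over $\Z[U]$. It is defined by counting holomorphic disks in a symmetric product of a Heegaard surface. These counts are rarely accessible directly, and many computations go through Dehn surgery instead. For a knot, the mapping cone formulas of \cite{IntSurg,RatSurg} recover the Floer homology of the surgeries from the knot Floer complex. Manolescu and Ozsv\'ath \cite[Theorem 1.1]{MO} proved a formula of this kind for integral surgeries on links in homology spheres.

Their theorem has since been generalized in two directions. Zemke \cite{Zemke} derived it from an exact triangle on the torus, and extended it to longitudinal surgeries on arbitrary links in closed three-manifolds. A formula for rational surgeries on links in $S^3$ follows from his bordered theory \cite{ZemkeBordered}, and was written out by Santoro and Zhou \cite[Section 6]{SZ}. All of these results about links have coefficients in $\Z/2\Z$. They do not compute the rank of Floer homology over $\Q$, nor its torsion, which can be nontrivial \cite{JM}. In this paper we prove a link surgery formula over $\Z$, for every link and all slopes. We use the canonical orientations of Abouzaid and Manolescu \cite{AM}.

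Let us first describe the result for an oriented link $L=L_1\cup\dots\cup L_\ell$ in an integral homology sphere $Y$. Set
\[
\Ring=\Z[[U_1,\dots,U_\ell]],\qquad \mathbb H(L)=\prod_{i=1}^\ell\Bigl(\tfrac12\lk(L_i,L-L_i)+\Z\Bigr).
\]
A Heegaard diagram $\He^L$ for $L$ gives a generalized Floer complex $\mathfrak A^-(\He^L,\s)$ over $\Ring$ for each $\s\in\mathbb H(L)$. It is defined as in \cite{MO}, with disks now counted with signs. For a sublink $M$, let $\psi^M:\mathbb H(L)\to\mathbb H(L-M)$ forget the coordinates of $M$ and subtract $\frac12\lk(L_i,M)$ from the others.

Fix slopes $\rs=(p_1/q_1,\dots,p_\ell/q_\ell)$ in lowest terms, with $q_i>0$. For $\m\in\Z^\ell$ define $\s(\m)\in\mathbb H(L)$, and for each $i$ define $\Lambda_i\in\Z^\ell$, by
\[
s_i(\m)=\lfloor m_i/q_i\rfloor+\tfrac12\lk(L_i,L-L_i),\qquad
(\Lambda_i)_j=\begin{cases}p_i& j=i,\\ q_j\lk(L_i,L_j)& j\ne i.\end{cases}
\]
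The input for our formula is an \emph{admissible surgery diagram} $\He$, which always exists (Section~\ref{sec:diagrams}). It contains a Heegaard diagram $\He^{L-M}$ for each sublink. Set
\begin{equation}\label{eq:C}
\C^-(\He,\rs)=\bigoplus_{M\subseteq L}\ \prod_{\m\in\Z^\ell}\mathfrak A^-\bigl(\He^{L-M},\psi^M(\s(\m))\bigr),
\end{equation}
\begin{equation}\label{eq:D}
\D^-(\m,\x)=\sum_{N\subseteq L-M}\ \sum_{\vec N}\bigl(\m+\Lambda_{\vec N},\,\Phi^{\vec N}_\m(\x)\bigr).
\end{equation}
Here $\vec N$ runs over the orientations of $N$, and $\Lambda_{\vec N}$ is the sum of the $\Lambda_i$ over the components on which $\vec N$ disagrees with $L$. The maps $\Phi^{\vec N}_\m$ are signed counts of holomorphic polygons, defined in Section~\ref{sec:statement}.

\begin{theorem}\label{thm:main}
Let $L$ be an oriented link in an integral homology sphere $Y$, let $\rs\in\Q^\ell$, and let $\He$ be an admissible surgery diagram. Then $(\C^-(\He,\rs),\D^-)$ is a chain complex, and there is an isomorphism of $\Z[[U]]$-modules
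\[
H_*(\C^-(\He,\rs))\cong\HFm(Y_\rs(L);\Z),
\]
where $U$ acts on the left as $U_1$. It takes the splitting over $\Z^\ell/\langle\Lambda_1,\dots,\Lambda_\ell\rangle$ to the splitting over $\spc$ structures, and it preserves relative gradings.
\end{theorem}

When all $q_i=1$, Equations~\eqref{eq:C} and \eqref{eq:D} have the form given in \cite{MO}, and their reduction modulo two is the model of the surgery complex constructed in \cite{Zemke}.

The hypothesis on $Y$ serves only to put the complex in the shape \eqref{eq:C}. In general we obtain an $\ell$-dimensional hypercube, whose vertices are completed link Floer complexes of the sublinks of $L$ with suitably twisted coefficients.

\begin{theorem}\label{thm:general}
Let $L$ be any link in a closed, connected, oriented three-manifold $Y$, let $\rs$ be any collection of non-meridional slopes, and let $\He$ be an admissible surgery diagram. For every $\Z[H^1(Y_\rs(L))]$-module $\mathcal V$, the surgery complex $\C^-(\He,\rs;\mathcal V)$ is chain homotopy equivalent over $\Ring$ to the $\ell$-pointed Floer complex of $Y_\rs(L)$ with coefficients in $\mathcal V$. Its homology is isomorphic to $\HFm(Y_\rs(L);\mathcal V)$.
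\end{theorem}

The hat, plus and infinity versions follow formally. For knots, a twisted formula modulo two appears in \cite[Section 2]{LR}. We work throughout with diagrams in which the meridians of $L$ are beta curves. We do not put signs on the arbitrary complete systems of \cite{MO}, such as those coming from grids, and we do not discuss four-manifold invariants.

Our starting point is Zemke's proof. The curves on the torus, the two cycles $\sigma$ and $\tau$, and the way of assigning powers of $U$ are his. We rewrite his local systems in terms of a cyclic cover of the torus, which accommodates all slopes at once; covers are used in a similar way by Nahm \cite{Nahm} and in the immersed curve picture of \cite{HRW}. The method of detecting an exact triangle and iterating it over a cube is that of \cite{BrDCov}.

The new ingredients concern signs, and there are three. First, the edges of the hypercube must be given signs which make its faces anticommute. Several choices do so, and they can have different homologies (Example~\ref{ex:unknot}). We place the edges in a category whose initial object is the surgery diagram itself, and associativity then selects the correct choice. Second, exactness over $\Z$ requires certain counts of quadrilaterals to be units, and certain infinite sums of triangles and quadrilaterals to fit together exactly. We deduce both facts from the $A_\infty$ relations, without orienting any space of quadrilaterals. Third, we show that over $\Z$ an extra basepoint does not change $\HFm$. Modulo two this is \cite[Proposition 6.5]{Links}. To control the signs we view the stabilized tori as circle bundles near a divisor, in the spirit of Biran and Khanevsky \cite{BK}.

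The paper is arranged as follows. Section~\ref{sec:conventions} lists the facts about orientations that we quote. Section~\ref{sec:diagrams} introduces surgery diagrams and their polygon maps, and Section~\ref{sec:polygons} computes the polygons that do not involve the alpha curves. In Section~\ref{sec:statement} we construct the surgery complex and state the surgery theorem at the chain level. Section~\ref{sec:triangle} establishes the exact triangle, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}. Twisted coefficients and the other versions of Floer homology are treated in Section~\ref{sec:beyond}.

\section{Conventions}\label{sec:conventions}

For $s\in\R$ we write $s^\pm=\max(\pm s,0)$. All Floer complexes are completed with respect to the $U$ variables. Heegaard surfaces are oriented as boundaries of their alpha handlebodies.

Let $(\Sigma,\etas^0,\dots,\etas^k,\ws)$ be an $\ell$-pointed Heegaard multi-diagram of genus $g$. Each collection has $n=g+\ell-1$ curves. A domain $\psi$ has \emph{inputs} $\x_j\in\T_{\eta^{j-1}}\cap\T_{\eta^j}$, $1\le j\le k$, and an \emph{output} $\y\in\T_{\eta^0}\cap\T_{\eta^k}$. Its \emph{side} on $\etas^j$ is oriented from $\x_j$ to $\x_{j+1}$, where $\x_0=\x_{k+1}=\y$, and the sides add up to $-\partial\psi$. The Maslov index $\mu(\psi)$ is taken for a fixed conformal structure. Thus it is additive, and rigid polygons have $\mu=2-k$. A domain is \emph{periodic} if its boundary is a combination of whole curves; we impose no condition at the basepoints.

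We give each torus an orientation and a Lie group Pin structure, and we trivialize the orientation line of each intersection point. Then each generator has a parity $|\x|\in\Z/2\Z$, and each domain of index $2-k$ has a signed count $\#\mathcal M(\psi)\in\Z$, which vanishes unless $\psi\ge0$. We denote all polygon maps by $f$, including the differential. We quote the following from \cite{AM}; see Section 7 there for diagrams with several basepoints, and \cite[Sections 11 and 12]{Seidel} for the general theory.

\begin{enumerate}
\item[(O1)] For each total domain separately, the counts satisfy
\[
\sum_{0\le i<j\le k}(-1)^{|\x_1|+\dots+|\x_i|-i}f\bigl(\x_1,\dots,\x_i,f(\x_{i+1},\dots,\x_j),\x_{j+1},\dots,\x_k\bigr)=0,
\]
except that for $k=1$ there are also boundary degenerations of index two. The alpha and beta degenerations through a given basepoint contribute with opposite signs.
\item[(O2)] An empty embedded bigon with convex corners counts $\pm1$, and so does a disjoint union of embedded triangles with convex corners. The two thin bigons between a curve and a small Hamiltonian translate count with opposite signs.
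\item[(O3)] The continuation and triangle maps associated to isotopies and handleslides in $\Sigma-\ws$ are chain homotopy equivalences.
\end{enumerate}

It is enough to know (O3) with all $U_i=0$, where it is part of the invariance of sutured Floer homology \cite[Theorem 1.2]{AM}. Indeed, the top generators used in the triangle maps remain cycles over $\Ring$ for grading reasons, and a map of finite free complexes over $\Ring$ is an equivalence if it is one modulo the $U_i$.

The complex $\CFm(\alphas,\betas,\ws)$ over $\Ring$ counts disks with weight $\prod U_i^{n_{w_i}}$. For $\ell=1$ its homology is $\HFm(Y;\Z)$.

\section{Surgery diagrams}\label{sec:diagrams}

\subsection{The model}\label{sec:model}

Fix a slope $p/q$ with $q>0$. Let $T$ be the quotient of the $(x,y)$-plane by the lattice spanned by $\lon=(1,-p)$ and $\mer=(0,q)$. We call $y$ the \emph{height}; on $T$ it is defined modulo $\Z$. Choose a smooth $q$-periodic function $F$ which vanishes except for a simple dip to $-\frac34$ supported in $(0,\frac12)+q\Z$, and a simple bump to $\frac34$ supported in $(\frac12,1)-p+q\Z$. Define three simple closed curves in $T$:
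\[
\gamma^*=\{y=0\},\qquad\gamma^0=\{x=0\},\qquad\gamma^1=\{x=\tfrac12+F(y)\}.
\]
We say that they have \emph{types} $*$, $0$ and $1$. Orient $\gamma^*$ to the right and the other two upward. Their homology classes are $p\mer+q\lon$, $\mer$ and $\mer$.

Put $w=(-\frac18,\frac12)$ and $z=(\frac18,\frac12)$, and let $\delta$ be the horizontal segment between them. The dip of $\gamma^1$ meets $\gamma^0$ in two points $\sigma^\pm$, and the bump meets it in two points $\tau^\pm$. The superscript is the sign of $\gamma^0\cdot\gamma^1$ at the point, and we call $\sigma$ or $\tau$ its \emph{letter}. Going up along $\gamma^0$ from height $0$, we meet in order
\begin{equation}\label{eq:order}
\sigma^+,\quad\sigma^-,\quad\delta,\quad\tau^-,\quad\tau^+,\quad\text{the $q$ points of }\gamma^*\cap\gamma^0.
\end{equation}
The small bigons with corners $\sigma^\pm$ and $\tau^\pm$ are the \emph{$\sigma$-tip} and the \emph{$\tau$-tip}. Up to the choice of $F$, the half-turn about $(0,\frac12)$ preserves the picture, exchanging $w$ with $z$ and $\sigma$ with $\tau$.

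The signed region between $x=0$ and $x=\frac12+F(y)$ gives a periodic domain $P_\sigma$ in $T$. It has multiplicity $0$ at $w$, $1$ at $z$, and $-1$ on the $\sigma$-tip. Likewise $P_\tau=[T]-P_\sigma$ has multiplicity $0$ at $z$, $1$ at $w$, and $-1$ on the $\tau$-tip.

Take a point of $\gamma^*\cap\gamma^0$. The horizontal segment of length $\frac12$ to its right, and the arcs of $\gamma^0$ and $\gamma^1$ going up from its ends to the first $\sigma^+$, bound an embedded triangle $\Delta_\sigma$. This misses $w$, $z$ and the $\sigma$-tip. Going left and down to the first $\tau^+$, we get a triangle $\Delta_\tau$ which misses $w$, $z$ and the $\tau$-tip. The horizontal sides of these $2q$ triangles cover $\gamma^*$ exactly once.

The \emph{punctured model} is obtained by removing a small disk from the region containing $w$, away from the horizontal circle through $w$.

\subsection{Heegaard diagrams}

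Let $L\subset Y$ be an oriented link with meridians $\mer_i$. Choose longitudes $\lon_i$, taking the Seifert longitudes if $Y$ is a homology sphere, and write the surgery slopes as $p_i\mer_i+q_i\lon_i$ with $q_i>0$.

\begin{definition}
A \emph{surgery diagram} $\He$ is a Heegaard diagram $(\Sigma,\alphas,\betas,\ws,\zs)$ for $L$, with two basepoints $w_i,z_i$ on each component, together with disjoint subsurfaces $F_1,\dots,F_\ell\subset\Sigma$. Each $F_i$ is identified, preserving orientation, with the punctured model for $p_i/q_i$, so that $\beta_i,w_i,z_i,\lon_i$ correspond to $\gamma^0,w,z,\lon$. The curves $\beta_j$ with $j>\ell$ miss the $F_i$, and the alpha curves miss a small disk neighborhood $D_i$ of each arc $\delta_i$.
\end{definition}

To construct one, start from a basic diagram as in \cite[Section 3.1]{MO}. There $w_i$ and $z_i$ are joined by an arc $\delta_i$ which crosses the meridian $\beta_i$ once and meets no other curve. Close up $\delta_i$ in $\Sigma-\betas$ to a simple closed curve, twist it along $\beta_i$ until it represents $\lon_i$, and let $F_i$ be a neighborhood of its union with $\beta_i$.

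The \emph{model curves} are the $\gamma_i^*,\gamma_i^0,\gamma_i^1\subset F_i$ and the $\beta_j$ for $j>\ell$. Let $N_j$ be a thin annulus around $\beta_j$, for $j>\ell$. The complement of the $F_i$ and the $N_j$ has $\ell$ components, which we call \emph{outer regions}. The $i$th one is attached to $F_i$ in the region of $w_i$.

We write $\os=(o_1,\dots,o_\ell)$ for a choice of $o_i\in\{w_i,z_i\}$, and $n_\os=\sum n_{o_i}$.

\begin{definition}
The diagram $\He$ is \emph{admissible} if every nonzero periodic domain $P\ge0$ bounded by alpha curves and model curves satisfies:
\begin{enumerate}
\item[(A1)] $n_\os(P)>0$ for every $\os$;
\item[(A2)] $\min(n_{w_i}(P),n_{z_i}(P))\ge2\,|\partial_\alpha P\cdot\gamma_i^*|$ for every $i$.
\end{enumerate}
\end{definition}

\begin{lemma}
Every surgery diagram becomes admissible after an isotopy of the alpha curves.
\end{lemma}

\begin{proof}
Choose many disjoint parallel copies of $\delta_i$ in $D_i$. A periodic domain has multiplicities $n_{w_i}$ and $n_{z_i}$ at the ends of each copy. On each side of each $\alpha_j$, push a finger through the adjacent component of $\Sigma-\alphas$ until it sweeps over one of these copies. The fingers can be taken disjoint. If $\alpha_j$ has coefficient $c$ in $\partial P$, then $P$ now takes the values $n_{o_i}(P)+c$ and $n_{o_{i'}}(P)-c$ for some $i,i'$. Thus $P\ge0$ and $n_\os(P)=0$ force $\partial_\alpha P=0$. The restriction of $P$ to each $F_i$ is then a multiple of $P_\sigma$ or $P_\tau$. These take both signs, so $P=0$. This gives (A1).

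Shrink the $D_i$, and take thin annuli around two horizontal circles which pass through $D_i$ just above and just below $\delta_i$. Isotope $\alphas$ by spinning the cores of these annuli through two full turns, keeping their boundaries fixed. For suitable directions, this adds $2\,\partial_\alpha P\cdot\gamma_i^*$ to the multiplicities along one core and subtracts it along the other. Hence (A2) holds. Every old region has a part outside the annuli, so (A1) persists. Finally, shrink the $D_i$ again.
\end{proof}

From now on $\He$ is admissible.

\subsection{Standard collections}

A \emph{translate} of a model curve is the graph of $a\cos\vartheta+b\sin\vartheta$ in a thin annular neighborhood of it, with $(a,b)$ generic and small. Two translates of the same curve meet twice and bound two thin bigons. The difference of these bigons is periodic, and we call linear combinations of such differences \emph{thin domains}. A thin domain has signed area zero, so it has a negative multiplicity unless it vanishes.

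A \emph{standard collection} $\etas$ consists of a translate $\eta_i$ of one of $\gamma_i^*,\gamma_i^0,\gamma_i^1$ for each $i\le\ell$, and a translate $\eta_j$ of $\beta_j$ for each $j>\ell$. If all the types are $*$, then $(\Sigma,\alphas,\etas,\ws)$ represents $Y_\rs(L)$. If the type is $1$ on the components of $M$ and $0$ on the others, then erasing the $z$ basepoints on $M$ gives a diagram $\He^{L-M}$ for $L-M$.

Consider a multi-diagram made of standard collections and possibly $\alphas$. For a domain $\psi$, let $t_i(\psi)$ be the total change of height along its sides on the standard curves in $F_i$. Set
\[
\nu(\psi)=\sum_i\bigl(\min(n_{w_i}(\psi),n_{z_i}(\psi))-|t_i(\psi)|\bigr).
\]

\begin{lemma}\label{lem:finite}
For each constant $K$, only finitely many domains $\psi\ge0$ have $\nu(\psi)\le K$. In particular, only finitely many have $n_\os(\psi)\le K$.
\end{lemma}

\begin{proof}
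The nonnegative domains with given corners are lattice points of a polyhedron, whose recession cone consists of the nonnegative periodic domains. Let $P\neq0$ lie in this cone. Since $P$ is not thin, collapsing the translates onto the model curves gives a nonzero domain, to which (A1) and (A2) apply. Also $t_i(P)=\pm\partial_\alpha P\cdot\gamma_i^*$, because $\partial P\cdot\gamma_i^*=0$. So each of the linear functions $n_\os+\sum\pm t_i$ is at least $\frac12n_\os(P)>0$ on $P$. It therefore has compact sublevel sets on the polyhedron. The function $\nu$ is the minimum of these finitely many functions.
\end{proof}

\subsection{Polygon maps}

Let $\widetilde T_i=\R^2/\langle(q_i,0)\rangle$. This is the infinite cyclic cover of the $i$th model torus on which the height is real valued. The preimage of a curve of type $0$ or $1$ consists of $q_i$ \emph{lines}. The preimage of a curve of type $*$ consists of circles, and we only use the one near height $0$. For a point on a line of type $0$, its \emph{level} $s\in\Z$ is the number of lifts of $\delta_i$ crossed in going along the line from height $0$ to the point, counted positively upward. It differs from the height divided by $q_i$ by at most $1$.

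A \emph{lifted collection} $c$ is a standard collection together with a choice of line for each of its curves of type $0$ or $1$. A \emph{lifted generator} for $(\alphas,c)$ or $(c,c')$ is an intersection point of the two tori, together with a lift of its point on the $i$th standard curve, for each $i\le\ell$. The lifts must lie on the chosen lines or circles. Let $\CFm(\alphas,c)$ and $\CFm(c,c')$ be the direct products of copies of $\Ring$ indexed by lifted generators. A \emph{lifted polygon} is a domain with lifted corners, such that its sides on the standard curves in $F_i$ lift to paths joining these corners. For a given domain, the lift of one corner determines all the others.

For a lifted generator $\x$ whose $i$th coordinate lies on a line of type $0$, at level $s$, put
\[
\kappa_i(\x)=\begin{cases}
s^-&\text{if $\x$ is a generator for a pair $(\alphas,c)$,}\\
s&\text{if the types are $(0,1)$ and the letter is $\tau$,}\\
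-s&\text{if the types are $(1,0)$ and the letter is $\tau$.}
\end{cases}
\]
In all other cases put $\kappa_i(\x)=0$. For a lifted polygon, define
\begin{equation}\label{eq:e}
e_i(\psi)=n_{w_i}(\psi)+\kappa_i(\x_1)+\dots+\kappa_i(\x_k)-\kappa_i(\y).
\end{equation}
This is additive under juxtaposition. From now on the polygon maps are
\[
f(\x_1,\dots,\x_k)=\sum_{\y}\ \sum_{\mu(\psi)=2-k}\#\mathcal M(\psi)\,U_1^{e_1(\psi)}\cdots U_\ell^{e_\ell(\psi)}\,\y,
\]
where the sums run over lifted generators and lifted polygons.

Only curves of type $0$ cross $\delta_i$. Consequently,
\begin{equation}\label{eq:level}
n_{z_i}(\psi)-n_{w_i}(\psi)=\text{the total change of level along the sides of type $0$ in $F_i$.}
\end{equation}

\begin{remark}
Label a lift at level $s$ by the monomial $W_i^{s^-}Z_i^{s^+}$, and put $U_i=W_iZ_i$. In a coordinate of type $0$, a disk in $\CFm(\alphas,c)$ then acts by $W_i^{n_{w_i}}Z_i^{n_{z_i}}$, as in link Floer homology. In a coordinate of type $1$, the lifts form a local system. For $q_i=1$ these are the coefficients of \cite{Zemke}.
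\end{remark}

We need to know that $f$ is well defined on the inputs that we will use. For polygons without an alpha side this will follow from Lemma~\ref{lem:index}. Call a lifted polygon on $\alphas,c_1,\dots,c_k$ \emph{allowed} if, in every coordinate $i\le\ell$:
\begin{itemize}
\item each input with types $(1,0)$ has letter $\sigma$ and level $\ge0$, or letter $\tau$ and level $\le0$;
\item either the sides of type $0$ are consecutive, or else the types are $(0,1,0)$ or $(0,1,*,0)$ and the two curves of type $0$ cross exactly once inside $D_i$.
\end{itemize}

\begin{lemma}\label{lem:allowed}
If $\psi\ge0$ is allowed, then $e_i(\psi)\ge0$ for all $i$, and $\sum e_i(\psi)\ge\nu(\psi)-2\ell$.
\end{lemma}

\begin{proof}
Fix $i$ and drop it from the notation. Split the sides of type $0$ into maximal consecutive runs. Using $s=s^+-s^-$ and the first condition, we can rewrite \eqref{eq:e} as
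\[
e=n_w+\sum_{\text{runs}}\bigl(s^-_{\rm start}-s^-_{\rm end}\bigr)+\sum_{\text{inputs of types }(0,1)}\bigl(s^-\text{ for }\sigma,\ s^+\text{ for }\tau\bigr).
\]
If there is at most one run, \eqref{eq:level} gives $e\ge\min(n_w,n_z)$.

Suppose there are two runs, from level $s_0$ to $s_1$ and from $s_2$ to $s_3$. Let $m,m'\ge0$ be the multiplicities in the two thin quadrants at the crossing in $D$, where $\delta$ passes through the first. The crossing is not a corner of $\psi$, so $m+m'=n_w+n_z$. The two runs change the level by $m-n_w$ and $n_z-m$, in some order. Therefore
\[
e\ge n_w-(n_w-m)^+-(m-n_z)^+\in\{n_w,\,m,\,m',\,n_z\},
\]
and $e\ge0$. If the first run ends at the letter $\sigma$, then $e=n_w+s_0^-+s_2^--s_3^-$. If it ends at $\tau$, then \eqref{eq:level} gives $e=n_z+s_0^++s_2^+-s_3^+$. In both cases
\[
e\ge\min(n_w,n_z)-|s_3-s_0|\ge\min(n_w,n_z)-|t|-2.\qedhere
\]
\end{proof}

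By Lemmas~\ref{lem:finite} and \ref{lem:allowed}, only finitely many domains contribute to a count of allowed polygons modulo any power of $(U_1,\dots,U_\ell)$. Such counts are therefore defined on the direct products. The relation (O1) holds whenever its total polygons are allowed, since all decompositions of a lifted polygon carry the same weight. Both boundary degenerations through $w_i$ have weight $U_i$, so each $\CFm(\alphas,c)$ is a chain complex.

\section{Polygons on standard collections}\label{sec:polygons}

In this section there are no alpha curves. A generator for a pair $(\etas,\etas')$ of standard collections has one coordinate in each $\eta_j\cap\eta'_j$. We call the coordinate \emph{positive} or \emph{negative} according to the sign of $\eta_j\cdot\eta'_j$ there, and we let $\gr(\x)$ be minus the number of negative coordinates. A \emph{top generator} is one which is positive in every coordinate where $\eta_j$ and $\eta'_j$ are homologous.

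\subsection{The index}

\begin{lemma}\label{lem:index}
Consider lifted collections $c_0,\dots,c_k$. Suppose that, in each coordinate $i\le\ell$, those of any given type are cyclically consecutive. Let $\psi$ be a lifted polygon. Then all its corners in $F_i$ between types $0$ and $1$ have the same letter. Put $o_i=z_i$ if there is such a corner and its letter is $\tau$, and $o_i=w_i$ otherwise. Then
\begin{equation}\label{eq:index}
\mu(\psi)=\gr(\x_1)+\dots+\gr(\x_k)-\gr(\y)+2n_\os(\psi),\qquad e_i(\psi)=n_{o_i}(\psi).
\end{equation}
\end{lemma}

\begin{proof}
The restriction of $\psi$ to $F_i$ extends over the puncture to $T$. Its boundary loop is thus null-homologous, and lifts to a loop in the plane. The sides of type $0$ follow one lift of $\gamma^0$, and those of type $1$ follow one lift of $\gamma^1$. Two such lifts meet in only one letter, which proves the first claim.

Let $\bar\psi_i$ be the projection to $T$ of the compact chain bounded by the planar loop. We claim that $n_{o_i}(\bar\psi_i)=0$. By symmetry assume $o_i=w_i$. After a translation, the loop lies near the union of $x=0$, $x=\frac12+F(y)$, and horizontal lines at integer heights. The lifts of $w$ have half-integer height and $x\in\Z-\frac18$. So each of them is joined to infinity by a horizontal ray missing the loop, and the claim follows. Hence $\psi|_{F_i}=\bar\psi_i+n_{o_i}(\psi)[T]$.

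The tangent directions of all our oriented curves lie in an interval of angles of length less than $\pi$. The index of a polygon in the plane is therefore the sum of $\gr$ over its inputs, minus $\gr$ of its output; this is the index formula for graded curves \cite[Proposition 11.13]{Seidel}. The same holds in the universal cover of $N_j$.

Subtract from $\psi$, for each $i$, $n_{w_i}(\psi)$ copies of the component of $\Sigma-\etas^0$ containing $w_i$. This lowers the index by $2\sum n_{w_i}(\psi)$, and leaves a domain supported in the $F_i$ and $N_j$. The formulas of Lipshitz and Sarkar \cite{Lipshitz,Sarkar} express its index as the sum of the indices of these pieces. The piece in $F_i$ is $\bar\psi_i+(n_{o_i}(\psi)-n_{w_i}(\psi))[T]$, and each copy of $[T]$ adds $2$ to those formulas. Summing gives the first equation.

If $o_i=w_i$, all the $\kappa_i$ vanish and $e_i=n_{w_i}$. If $o_i=z_i$, the sides of type $0$ form a single path, each end of which is a $\tau$ corner or has level $0$. Then \eqref{eq:e} reads $e_i=n_{w_i}+s_{\rm end}-s_{\rm start}$, which is $n_{z_i}$ by \eqref{eq:level}.
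\end{proof}

All sequences of standard collections used below satisfy the hypothesis of this lemma, and $\os$ will denote the basepoints that it specifies. By Lemma~\ref{lem:finite}, their polygon maps involve finitely many domains. Note also that two domains with the same corners and the same $n_{o_i}$ differ in $F_i$ by
\begin{equation}\label{eq:periodic}
aP+(\text{a thin domain}),\qquad a\in\Z.
\end{equation}
Here $P=P_\sigma$ if $o_i=w_i$ and $P=P_\tau$ if $o_i=z_i$, and $a=0$ unless both types $0$ and $1$ occur.

\subsection{Small triangles}

We will meet four kinds of embedded triangles with convex corners in $F_i$ or $N_j$. We call them \emph{small}.
\begin{enumerate}
\item[(T1)] Three translates of one curve cut out six triangles. Take the one whose corners are all positive.
\item[(T2)] Two translates are crossed by a third curve. Take the part of a thin bigon between that crossing and an intersection point of the translates. This point is the positive one if it is an input, and the negative one if it is the output.
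\item[(T3)] The types are $*,0,1$ in cyclic order. Take a triangle $\Delta_\sigma$ or $\Delta_\tau$.
\item[(T4)] The types are $(0,1,0)$ or $(1,0,1)$, and the positive intersection of the first and last curves lies along the boundary of the $\sigma$-tip. Take the overlap of the two copies of the tip. Its corners are all positive.
\end{enumerate}

\begin{lemma}\label{lem:small}
Let $\Delta$ be a union of small triangles, one in each $F_i$ and each $N_j$. Then $\Delta$ is the only nonnegative domain with these corners and with $n_\os=0$.
\end{lemma}

\begin{proof}
Let $\psi$ be such a domain. In $F_i$ it differs from $\Delta$ as in \eqref{eq:periodic}. If both types $0$ and $1$ occur, the multiplicity of $\psi$ at the basepoint other than $o_i$ is $a$, so $a\ge0$. In cases (T2) and (T3) the multiplicity on the relevant tip is $-a$, so $a=0$.

In case (T4) the multiplicity on the tip is $1-a$, so $a\le1$. At the output corner, the multiplicities in the two wide quadrants add up to one more than those in the two thin quadrants. If $a=1$ both wide multiplicities vanish, which is impossible. So $a=0$ here too.

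A nonzero thin domain is negative on at least two of the six triangles in case (T1), and on a whole thin bigon in the other cases. Adding $\Delta$ cannot make it nonnegative. Thus $\psi=\Delta$ in every $F_i$. It follows that $\psi$ vanishes on the outer regions, and the same argument applies in each $N_j$.
\end{proof}

\subsection{Bigons}

\begin{lemma}\label{lem:bigons}
Let $\x$ be a lifted top generator for $(c,c')$. Then
\[
f(\x)=\sum_j\pm(\x_j'-\x_j''),
\]
where $j$ runs over the coordinates in which the two curves are homologous. The generators $\x_j'$ and $\x_j''$ are obtained by moving the $j$th coordinate forward and backward to the next negative point, of the same letter if there is one. (They coincide unless that coordinate lies on a line.) The signs do not depend on the lift of $\x$.
\end{lemma}

\begin{proof}
By \eqref{eq:index}, a nonnegative bigon of index one from $\x$ has $n_\os=0$, has weight $1$, and changes exactly one coordinate $j$. By \eqref{eq:periodic} it vanishes on $F_i$ for $i\ne j$. If the $j$th curves are translates of each other, it is one of the two thin bigons, and (O2) applies.

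Otherwise, its restriction to $F_j$ is a tip plus $aP$, and positivity gives $a\in\{0,1\}$. For $a=0$ the domain is the tip, which counts $\pm1$. For $a=1$ there may be many domains, since $P_\tau$ covers an outer region. However, they all move the $j$th coordinate in the direction opposite to the tip. So it suffices to show that their total count cancels that of the tip. In other words, we must show that $\x$ is a cycle in the ordinary complex $\widehat{\mathit{CF}}(\etas,\etas',\os)$ of the underlying collections.

Let $d$ be the number of homologous pairs. The $\spc$ class of $\x$ contains exactly $2^d$ generators, and it is torsion by \eqref{eq:index}. The curves $\gamma^0$ and $\gamma^1$ are isotopic in $T-o_i$, and moving a curve across the puncture is a sequence of handleslides. By (O3), we may therefore compute the homology from a diagram in which all homologous pairs are translates. In that diagram each torsion $\spc$ structure has $2^d$ generators, and the differential vanishes by (O2). The homology in the class of $\x$ thus has rank $2^d$, so the original differential vanishes on this class.
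\end{proof}

\section{Statement of the surgery theorem}\label{sec:statement}

\subsection{Signs}

Define a category $\I_i$ as follows. Its objects are the circle $*$ and the $2q_i$ lines in $\widetilde T_i$. Apart from identities, there is a morphism $\sigma$ from each line of type $0$ to the line of type $1$ on its right, a morphism $\tau$ to the line of type $1$ on its left, and exactly one morphism from $*$ to each line. The product $\I=\I_1\times\dots\times\I_\ell$ has an initial object, again denoted by $*$. We write $ab$ for $a$ followed by $b$.

Give the types $*,0,1$ the lengths $0,1,2$, and for an object $c$ put $|c|=\sum|c_i|$. The length of $a:c\to c'$ is $|a|=|c'|-|c|$. An \emph{edge} is a morphism of length one.

Choose a standard collection for each element of $\{*,0,1\}^\ell$. Every object of $\I$ then determines a lifted collection. For a morphism $a:c\to c'$ other than an identity, let $\Theta_a\in\CFm(c,c')$ be the sum of the lifted top generators whose $i$th letter is $a_i$ whenever $a_i\in\{\sigma,\tau\}$. These are all lifts of a single point, which has $\gr=0$.

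With the product orientations on the tori, the parity of a generator differs from $\gr$ by a constant. This constant is zero, because there are triangles of index zero with all corners positive. We reverse the orientation of the torus of $c$ when $|c|$ is odd. Then $\Theta_a$ has the parity of $|a|$.

\begin{proposition}\label{prop:signs}
We have $f(\Theta_{a_1},\dots,\Theta_{a_k})=0$ for $k\ne2$. After multiplying each $\Theta_a$ by a sign, we also have
\begin{equation}\label{eq:product}
(-1)^{|a|}f(\Theta_a,\Theta_b)=\Theta_{ab}
\end{equation}
for all composable $a$ and $b$.
\end{proposition}

\begin{proof}
For $k=1$ the sum in Lemma~\ref{lem:bigons} telescopes. For $k\ge2$, a contributing domain satisfies $2-k=-\gr(\y)+2n_\os$ by \eqref{eq:index}. Hence $k=2$, $\gr(\y)=0$ and $n_\os=0$. Lemma~\ref{lem:index} also determines the letters of $\y$, so $\y$ is a term of $\Theta_{ab}$. In each coordinate the three corners are those of a triangle (T1), (T2) or (T3). By Lemma~\ref{lem:small} there is a single domain, and it has one lift ending at each term of $\Theta_{ab}$. By (O2), $f(\Theta_a,\Theta_b)=\pm\Theta_{ab}$.

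Write $\Theta_a\cdot\Theta_b$ for the left side of \eqref{eq:product}. By (O1) and the vanishing just proved, this product is associative. For $c\ne*$, let $\Theta_{*c}$ correspond to the morphism $*\to c$, and choose its sign arbitrarily. For $a:c\to c'$, choose the sign of $\Theta_a$ so that $\Theta_{*c}\cdot\Theta_a=\Theta_{*c'}$. If $b:c'\to c''$, then
\[
\Theta_{*c}\cdot(\Theta_a\cdot\Theta_b)=\Theta_{*c'}\cdot\Theta_b=\Theta_{*c''}=\Theta_{*c}\cdot\Theta_{ab},
\]
which proves \eqref{eq:product}.
\end{proof}

For an edge $a$ which starts at $c$ and changes the $i$th coordinate, let $\epsilon(a)=(-1)^{|c_1|+\dots+|c_{i-1}|}$, multiplied by $-1$ if $a_i=\tau$. Set
\[
\Theta=\sum_{\text{edges }a}\epsilon(a)\,\Theta_a.
\]
Every morphism of length two factors into edges in exactly two ways, and the two products of signs are opposite. Hence $f(\Theta,\dots,\Theta)=0$ for any number of inputs.

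\subsection{The surgery complex}

Define
\[
\mathcal T=\bigoplus_{c\in\I}\CFm(\alphas,c),\qquad\D^-\x=f(\x)+f(\x,\Theta)+f(\x,\Theta,\Theta)+\cdots.
\]
Along the polygons counted here the types are nondecreasing, in the order $*<0<1$. So these polygons are allowed. Since $\Theta$ is odd, (O1) gives $\D^-\circ\D^-=0$.

\begin{definition}
The \emph{surgery complex} $\C^-(\He,\rs)$ is the subcomplex of $\mathcal T$ given by the objects with no coordinate equal to $*$.
\end{definition}

Grouped by types, it is an $\ell$-dimensional hypercube. Its differential counts polygons only on the curves of the diagrams $\He^{L-M}$. At the other end of $\mathcal T$ we find $\CFm(\alphas,*)$, the $\ell$-pointed Floer complex of $Y_\rs(L)$.

\begin{theorem}\label{thm:surgery}
For any $Y$, $L$, $\rs$ and admissible $\He$, there is a chain homotopy equivalence
\[
\CFm(\alphas,*)\simeq\C^-(\He,\rs)
\]
over $\Ring$, which preserves $\spc$ structures and relative gradings.
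\end{theorem}

\subsection{Gradings}\label{sec:gradings}

Let $\x$ be a generator of $\CFm(\alphas,*)$, and $\y$ a lifted generator of $\CFm(\alphas,c)$. Go from $\x$ to $\Theta_{*c}$ along the curves of $*$, from there to $\y$ along the lifted curves of $c$, and back along $\alphas$. The resulting cycle in $\Sigma$ has a well-defined class in $H_1(Y_\rs(L))$. This extends the usual difference class of two generators, and we use it in the usual way to attach to $\y$ a $\spc$ structure $\ux$ on $Y_\rs(L)$.

The class vanishes exactly when there is a lifted triangle $\psi$ with inputs $\x,\Theta_{*c}$ and output $\y$. In that case, set
\[
\deg\y=\deg\x-\mu(\psi)+2\textstyle\sum_i e_i(\psi)-|c|.
\]
Two choices of $\psi$ differ by thin domains and by a periodic domain for $(\alphas,*)$. So $\deg\y$ is well defined modulo the divisibility of $c_1(\ux)$. (If no $\x$ represents $\ux$, Theorem~\ref{thm:surgery} says that the corresponding summand is contractible, and we do not grade it.)

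Let $\psi'$ be a lifted polygon from $\y$ to $\y'$ with $k$ edge inputs. Moving the lift of an input $\Theta_a$ along a line amounts to adding the difference of two bigons from Lemma~\ref{lem:bigons}. This changes neither $\mu$ nor the $e_i$, and neither does adding a thin domain. After such changes, $\psi*\psi'$ becomes the juxtaposition of lifted small triangles with a lifted triangle from $\x,\Theta_{*c'}$ to $\y'$. The same operation on boundary cycles shows that $\y$ and $\y'$ have the same $\spc$ structure. If $\mu(\psi')=1-k$, we get $\deg\y'-2\sum e_i(\psi')=\deg\y-1$. Thus $\D^-$ preserves $\ux$ and has degree $-1$.

\subsection{Links in homology spheres}\label{sec:spheres}

Suppose that $Y$ is an integral homology sphere. Let us put the surgery complex in the form \eqref{eq:C}.

Take a lifted generator $\x$ with all types $0$, and let $A_i(\x)$ be its Alexander gradings. Let $k_i+\frac12$ be the height of the first lift of $\delta_i$ above its $i$th coordinate, on the same line. Its level is $\lfloor k_i/q_i\rfloor$. Define its \emph{index} $\m\in\Z^\ell$ by
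\[
m_i=k_i+q_i\bigl(A_i(\x)-\tfrac12\lk(L_i,L-L_i)\bigr).
\]
Each intersection point has exactly one lift of each index, and this lift has levels $s_i(\m)-A_i(\x)$. By \eqref{eq:level}, lifted bigons preserve the index.

We extend the index to all types in $\{0,1\}^\ell$ by requiring that it be preserved by lifted polygons with inputs $\Theta_a$ whose letters are all $\sigma$. Such domains exist between any two generators, because $H_1(Y)=0$. Their height changes $t_j$ depend only on the two generators, because the meridians are independent in $H_1(Y-L)$. So the index is well defined. In coordinates of type $0$ we continue to write the level as $s_i(\m)-A_i(\x)$.

After erasing the $z$ basepoints on $M$, the diagram $\He^L$ is isotopic to $\He^{L-M}$, and the $\sigma$ triangles give the usual identification of their Alexander gradings. Erasing these basepoints shifts the gradings by $\psi^M$; see \cite[Section 3.7]{MO}. So $A_i$ is the Alexander grading of $L-M$ plus $\frac12\lk(L_i,M)$.

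Next, compare two polygons which differ in their $i$th letter. The difference of their standard sides, $\tau$ minus $\sigma$, is a cycle of the form $-\lon_i+\sum_ja_j\mer_j$, up to the curves $\beta_j$ with $j>\ell$. It is null-homologous in $Y-L$, so $a_i=0$ and $a_j=\lk(L_i,L_j)$ for $j\ne i$. Its vector of heights is $\Lambda_i$. Thus a letter $\tau$ in the $i$th coordinate shifts the index by $\Lambda_i$.

Encode the letters on a sublink $N$ as an orientation $\vec N$, which disagrees with $L$ where the letter is $\tau$. Let $\Phi^{\vec N}_\m$ be the corresponding part of $\D^-$. It is a sum over the orderings of the components of $N$. Put $\s=\s(\m)$ and $\s'=\s(\m+\Lambda_{\vec N})$. By \eqref{eq:e} and \eqref{eq:level}, a polygon from $\x$ to $\y$ is counted with exponents
\[
e_i=\begin{cases}
n_{w_i}&L_i\subseteq M,\\
n_{w_i}+(A_i(\x)-s_i)^+&L_i\subseteq N,\text{ letter }\sigma,\\
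n_{z_i}+(s_i-A_i(\x))^+&L_i\subseteq N,\text{ letter }\tau,\\
n_{w_i}+(A_i(\x)-s_i)^+-(A_i(\y)-s'_i)^+&\text{otherwise.}
\end{cases}
\]
For $N=\emptyset$ this is the differential of $\mathfrak A^-(\He^{L-M},\psi^M(\s))$. For $N\neq\emptyset$ it is the inclusion map of \cite{MO}, followed by a count of polygons. We have obtained \eqref{eq:C} and \eqref{eq:D}.

Finally, $H_1(Y_\rs(L))$ is the quotient of $\bigoplus H_1(F_i)$ by the classes $\gamma_i^*$ and $\lon_i-\sum_{j\neq i}\lk(L_i,L_j)\mer_j$. Taking heights identifies it with $\Z^\ell/\langle\Lambda_1,\dots,\Lambda_\ell\rangle$. Hence two lifted generators have the same $\spc$ structure exactly when their indices agree in this quotient.

\begin{example}\label{ex:unknot}
For zero surgery on the unknot, take $\Sigma=T$ and let $\alpha$ be a translate of $\gamma^*$. The surgery complex is the product, over $s\in\Z$, of the cones of $\pm(U^{s^-}-U^{s^+})$ on $\Z[[U]]$. The relative sign is the one imposed by $f(\Theta,\Theta)=0$. Only $s=0$ contributes, and we get $\Z[[U]]^2=\HFm(S^1\times S^2;\Z)$. Changing the sign of the $\tau$ edge would give a complex with the same reduction modulo two, but with homology $(\Z/2\Z)[[U]]$.
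\end{example}

\section{A surgery exact triangle}\label{sec:triangle}

Fix $k\le\ell$, and fix an object of $\I_i$ for each $i\ne k$. Let $X_0$, $X_1$ and $X_2$ be the formal sums of the objects of $\I$ which have these coordinates, and whose $k$th coordinate has type $*$, $0$ and $1$ respectively. Denote the components of $\Theta$ between them by $u\in\CFm(X_0,X_1)$ and $\theta\in\CFm(X_1,X_2)$. They are cycles, and $f(u,\theta)=0$. Let $(C,D)$ be the subquotient complex $\bigoplus_{j=0}^2\CFm(\alphas,X_j)$ of $\mathcal T$.

\begin{proposition}\label{prop:triangle}
The complex $C$ is contractible over $\Ring$.
\end{proposition}

Modulo two, and for $q_k=1$, this is Zemke's exact triangle \cite{Zemke}.

\subsection{The set-up}

Take second copies $X_3,X_4,X_5$ of $X_0,X_1,X_2$, on new translates. In the $k$th coordinate there are now just two curves of each type. There we allow the second to be any small perturbation of the first which meets it twice; this does not affect Sections~\ref{sec:diagrams} and \ref{sec:polygons}. We use this freedom to arrange that:
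\begin{itemize}
\item the positive intersection of the two curves of type $0$ lies along the boundary of the $\sigma$-tip, and so does that of the two curves of type $1$;
\item the negative intersection of the two curves of type $0$ lies in $D_k-\delta_k$.
\end{itemize}
Define $u'$ and $\theta'$ in the same way as $u$ and $\theta$, so that $f(u',\theta')=0$, and let $(C',D')$ be the resulting complex. We will construct two further elements, $v\in\CFm(X_2,X_3)$ and $h\in\CFm(X_2,X_4)$:
\[
X_0\xrightarrow{\ u\ }X_1\xrightarrow{\ \theta\ }X_2\xrightarrow{\ v\ }X_3\xrightarrow{\ u'\ }X_4\xrightarrow{\ \theta'\ }X_5.
\]
Orient the three new tori so that the top generators defining $v$, $u'$ and $\theta'$ are odd.

\begin{lemma}\label{lem:nearest}
Let $c$ be a summand of $X_j$ and $c'$ its copy in $X_{j+3}$. Let $\mathbf 1_c$ be the sum of all lifted top generators for $(c,c')$. Then $f(\,\cdot\,,\mathbf 1_c):\CFm(\alphas,c)\to\CFm(\alphas,c')$ is an isomorphism of modules.
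\end{lemma}

\begin{proof}
Collapsing $c'$ onto $c$ turns a nonnegative triangle into a nonnegative bigon with the same exponents $e_i$. If this bigon is zero, the triangle is a union of triangles (T2), since adding a thin domain would create a negative multiplicity. So the map is $G+G'$, where $G$ is the nearest point bijection with signs, and every term of $G'$ comes from a nonzero bigon.

A term of $(G^{-1}G')^K$ with no power of $U$ gives a sum of $K$ nonzero nonnegative bigons with all $e_i=0$. This sum has $\min(n_{w_i},n_{z_i})=0$ for all $i$, so Lemma~\ref{lem:finite} bounds $K$. Hence $G^{-1}G'$ is nilpotent modulo the $U_i$, and $G+G'$ is invertible by completeness.
\end{proof}

\subsection{The two connecting elements}

For a line $\lambda$ in $\widetilde T_k$, let $v_\lambda$ be the sum of the lifted top generators between the corresponding summand of $X_1$ or $X_2$ and $X_3$. It is a cycle by Lemma~\ref{lem:bigons}, and $\gr(v_\lambda)=-1$.

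\begin{lemma}\label{lem:v}
There is a sum $v=\sum\pm v_\lambda$ over the lines of type $1$ such that $f(\theta,v)=0$. Moreover, $f(u,\theta,v)$ is the sum of all lifted top generators for $(X_0,X_3)$, with coefficients $\pm1$.
\end{lemma}

\begin{proof}
Mark a generic point on the $k$th curve of $X_3$. Let $f_t$ count each polygon with an extra factor $t^a$, where $t$ is a variable and $a$ is the multiplicity of its side at the marked point. These weights are additive, so (O1) holds for $f_t$. We still have $f_t(v_\lambda)=0$.

By \eqref{eq:index}, the outputs of $f_t(\theta,v)$ are top generators and its domains have $n_\os=0$. By Lemma~\ref{lem:small}, in $F_k$ these domains are the $2q_k$ triangles $\Delta_\sigma$ and $\Delta_\tau$. So, for each line $\lambda$ of type $0$, the coefficient of $v_\lambda$ in $f_t(\theta,v)$ is a sum of two signed powers of $t$, one from each adjacent line. Only one of the $2q_k$ triangles contains the marked point. Going around the cylinder, we can choose the signs in $v$ one at a time so that all the coefficients vanish, except the one involving that triangle. Thus
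\[
f_t(\theta,v)=\pm t^a(1+\varepsilon t)\,v_{\lambda_0}
\]
for one line $\lambda_0$ and some $\varepsilon=\pm1$.

By \eqref{eq:index} again, $f_t(u,\theta,v)$ is a combination of lifted top generators $\x$, with coefficients $g_\x\in\Z[t,t^{-1}]$. The relation (O1) for $u,\theta,v$ reduces to
\[
f_t\bigl(f_t(u,\theta,v)\bigr)+f_t\bigl(u,f_t(\theta,v)\bigr)=0.
\]
Let $\x^-$ be obtained from $\x$ by making the $k$th coordinate negative, and take the coefficient of $\x^-$. The two thin bigons from $\x$ to $\x^-$ have opposite signs, and their sides on $X_3$ differ by the whole curve. In $f_t(u,v_{\lambda_0})$, the coefficient of $\x^-$ comes from a single domain, of kind (T2) in $F_k$. We obtain
\[
(1-t)\,g_\x=\pm t^{a'}(1+\varepsilon t).
\]
Setting $t=1$ shows that $\varepsilon=-1$. Hence $g_\x=\pm t^{a'}$, and both claims follow.
\end{proof}

\begin{lemma}\label{lem:h}
There is an odd element $h\in\CFm(X_2,X_4)$ with $f(h)+f(v,u')=0$. It is a sum, with coefficients $\pm1$, of all the lifted top generators whose $k$th coordinate has letter $\sigma$ and level $\ge0$, or letter $\tau$ and level $\le0$.
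\end{lemma}

\begin{proof}
Fix a line of type $0$ in $X_4$. Let $H^\pm_\sigma[s]$ be the sum of the lifted generators whose $k$th coordinate is the positive (respectively negative) point on this line with letter $\sigma$ and level $s$, and whose other coordinates are positive. Define $H^\pm_\tau[s]$ similarly. The types are now $(1,0)$, so the negative points are those near $\sigma^+$ and $\tau^+$.

By \eqref{eq:index}, the outputs of $f(v,u')$ have $\gr=-1$, and the domains have $n_\os=0$. Suppose the $k$th coordinate of the output were positive, say with letter $\sigma$. Lifting the boundary to the plane shows that the horizontal side joins adjacent lines. So, away from the thin bigons, the domain in $F_k$ would be $\Delta_\sigma$ minus the $\sigma$-tip, plus $aP_\sigma$. This has multiplicity $a$ at $z_k$ and $-1-a$ on the tip, so it is not nonnegative. The letter $\tau$ is symmetric. Hence the $k$th coordinate is the negative one, and Lemma~\ref{lem:small} applies with (T3). On our line we get
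\[
f(v,u')=\pm H_\sigma^-[0]\pm H_\tau^-[0].
\]
By Lemma~\ref{lem:bigons} and \eqref{eq:order},
\[
f(H^+_\sigma[s])=\pm\bigl(H^-_\sigma[s]-H^-_\sigma[s+1]\bigr),\qquad
f(H^+_\tau[s])=\pm\bigl(H^-_\tau[s]-H^-_\tau[s-1]\bigr),
\]
with signs independent of $s$. So on this line we can take $h=\pm\sum_{s\ge0}H^+_\sigma[s]\pm\sum_{s\le0}H^+_\tau[s]$. It is odd because $f(v,u')$ is even.
\end{proof}

\subsection{Exactness}

\begin{proof}[Proof of Proposition~\ref{prop:triangle}]
Let $b=u+\theta+v+h+u'+\theta'$ and $E=f(b)+f(b,b)+f(b,b,b)+\cdots$. Write $E_{ij}$ for the component in $\CFm(X_i,X_j)$. By Lemmas~\ref{lem:v} and \ref{lem:h}, $E_{ij}=0$ for $j-i\le2$. The next components are
\[
E_{03}=f(u,\theta,v),\qquad E_{14}=f(\theta,h)+f(\theta,v,u'),\qquad E_{25}=f(h,\theta')+f(v,u',\theta').
\]
Since $b$ is odd, (O1) shows that these three elements are cycles. By \eqref{eq:index} they are integer combinations of lifted top generators. Lemma~\ref{lem:bigons} then forces adjacent lifts to have equal coefficients. So $E_{j,j+3}=\sum_cn_c\mathbf 1_c$, where $c$ runs over the summands of $X_j$ and $n_c\in\Z$.

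We claim that $n_c=\pm1$. For $j=0$ this is Lemma~\ref{lem:v}. For $j=1,2$, we compute $n_c$ at a lift whose $k$th coordinate has very large height. Only finitely many domains are involved, and the heights occurring in $v$, in $u'$ and in the $\tau$ part of $h$ are bounded above. So only the $\sigma$ part of $h$ contributes, and by Lemma~\ref{lem:index} the other input has letter $\sigma$ as well. The corners in $F_k$ are those of (T4). By Lemma~\ref{lem:small} and (O2), $n_c=\pm1$.

For $0\le j-i\le3$, let $B_{ij}:\CFm(\alphas,X_i)\to\CFm(\alphas,X_j)$ be the corresponding component of $\x\mapsto f(\x)+f(\x,b)+f(\x,b,b)+\cdots$. All the polygons here are allowed, by Lemma~\ref{lem:h} and our choice of crossing in $D_k$. The $B_{ij}$ with $j\le2$ make up $D$, and those with $i\ge3$ make up $D'$. Let $H:C\to C'$ be the sum of the remaining ones, and set
\[
\Xi=D'H+HD.
\]
By (O1), the component of $\Xi$ from $X_i$ to $X_j$ vanishes for $j-i\le2$. For $j-i=3$ it is $\x\mapsto(-1)^{|\x|}f(\x,E_{ij})$, which is an isomorphism by Lemma~\ref{lem:nearest}. Thus $\Xi$ is a triangular matrix with invertible diagonal entries, and so it is invertible. Since $D'\Xi=D'HD=\Xi D$, we conclude that
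\[
\mathrm{id}_C=D\,(\Xi^{-1}H)+(\Xi^{-1}H)\,D.\qedhere
\]
\end{proof}

\section{Proof of the surgery theorem}\label{sec:proof}

\subsection{Iterating the exact triangle}

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
For $0\le k\le\ell$, let $\C_k$ be the subquotient of $\mathcal T$ given by the objects with $c_i\ne*$ for $i\le k$ and $c_i=*$ for $i>k$. Then $\C_0=\CFm(\alphas,*)$ and $\C_\ell=\C^-(\He,\rs)$. The component of $\D^-$ from $\C_{k-1}$ to $\C_k$, multiplied by $(-1)^{|\x|}$, is a chain map. Its cone is isomorphic to the subquotient $\C_{k-1}\oplus\C_k$ of $\mathcal T$.

Filter this cone by $\sum_{i\ne k}|c_i|$. The filtration is finite and split as a filtration of modules, and its graded pieces are finite sums of the complexes $C$ from Section~\ref{sec:triangle}. By Proposition~\ref{prop:triangle} the cone is contractible. So $\C_{k-1}\to\C_k$ is a chain homotopy equivalence. By Section~\ref{sec:gradings}, it preserves $\spc$ structures and is homogeneous. We now compose these $\ell$ maps.
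\end{proof}

\subsection{Index zero/three stabilizations}

It remains to compare the $\ell$-pointed Floer complex with the one-pointed complex. Fix a $\spc$ structure $\ux$. Call a weakly admissible diagram \emph{$\ux$-finite} if, for every $d$, there are only finitely many nonnegative domains of index at most $d$ between generators in $\ux$. A one-pointed diagram which is strongly $\ux$-admissible has this property. Indeed, \cite[Lemma 4.14]{HolDisk} gives finiteness for each index, and adding $[\Sigma]$ raises the index by two.

Let $\mathcal G=(\Sigma,\alphas,\betas,\ws)$ be a $\ux$-finite diagram with $k$ basepoints and $n$ alpha curves. Choose a new point $w'$ near $w_1$, and a holomorphic coordinate $\zeta$ centered at $w'$, in which the area form is flat. For small $r>0$, let $\mathcal G'$ be obtained by adding $w'$, with variable $U'$, and the circles
\[
\alpha'=\{|\zeta+r/2|=r\},\qquad\beta'=\{|\zeta-r/2|=r\}.
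\]
They meet in two points $x^\pm$. There are two crescents from $x^+$ to $x^-$, and a lens containing $w'$ from $x^-$ to $x^+$. Put $\gr(x^+)=0$ and $\gr(x^-)=-1$. A domain $\psi$ from $\x\times a$ to $\y\times a'$ determines a domain $\phi$ in $\mathcal G$, which agrees with it outside the circles. Lipshitz's formula gives
\begin{equation}\label{eq:stab}
\mu(\psi)=\mu(\phi)+2n_{w'}(\psi)+\gr(a)-\gr(a').
\end{equation}
In particular, $\mathcal G'$ is again $\ux$-finite.

\begin{proposition}\label{prop:stab}
For small $r$ and suitable almost complex structures, $\iota(\x)=\x\times x^+$ defines a quasi-isomorphism $\CFm(\mathcal G,\ux)\to\CFm(\mathcal G',\ux)$ over $\Z[[U_1,\dots,U_k]]$.
\end{proposition}

\begin{proof}
\emph{Step 1: almost complex structures.} Let $X=\Sym^{n+1}(\Sigma)$. For $v\in\Sigma$ let $V_v=v+\Sym^n(\Sigma)$, and identify $V=V_{w'}$ with $\Sym^n(\Sigma)$. Let $Q\supseteq\ws$ consist of one point in each region of $\mathcal G$. By \cite{Perutz}, $X$ has a K\"ahler form which is a product away from the diagonal, so that the tori are Lagrangian. The crescents have equal areas, so the area of a strip is determined by its endpoints, $\phi$ and $n_{w'}$. By Gromov compactness and continuation, we may compute $\CFm(\mathcal G',\ux)$ with any regular path of almost complex structures which is close to the standard one and keeps $V$ and the $V_v$, $v\in Q$, holomorphic.

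These divisors have normal crossings. Choose a tubular neighborhood $\pi:\mathcal N\to V$, identified with a disk bundle in the normal line bundle $\mathcal L$, such that each $V_v\cap\mathcal N$, $v\in Q$, is a union of fibers. Near $\T_\alpha\cup\T_\beta$ we take it to be the product with the $\zeta$-disk. For small $r$ the tori $\T_\alpha\times\alpha'$ and $\T_\beta\times\beta'$ lie in $\mathcal N$.

Take a regular nearly symmetric path $J_s$ on $V$, and a path of unitary connections on $\mathcal L$ which is trivial near the tori. Together they define a path $\widetilde J_s$ on $\mathcal N$ for which $\pi$ is holomorphic. After shrinking $\mathcal N$, it extends to a path on $X$ of the kind described above. For generic connections, the strips in $\mathcal N$ are regular: those inside a fiber are regular automatically, and along the others the connection perturbs the vertical equation freely on an open set. This condition is independent of $r$, since $\widetilde J_s$ is invariant under scaling the fibers. A generic extension outside $\mathcal N$ makes the other strips regular, for all $r$ in a sequence tending to $0$.

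\emph{Step 2: for small $r$, every strip of index one with $\mu(\phi)\le1$ lies in $\mathcal N$.} Suppose not. By $\ux$-finiteness and \eqref{eq:stab}, there is a sequence of strips leaving $\mathcal N$, with $r\to0$ and with fixed endpoints, $\phi$ and $n_{w'}$.

Let $\mathcal X$ be the blow-up of $X\times\CC$ along $V\times\{0\}$. Since $\widetilde J_s$ is linear near $V$, it lifts to $\mathcal X$. The lift is tamed by the pullback of the product form, plus a small multiple of a closed form which is positive on the exceptional spheres. Near the tori we take the latter to be a $U(2)$-invariant form on the blow-up of $\CC^2$. Regard each strip as a map to the fiber of $\mathcal X$ over $r$. The tori are Lagrangian in the fibers and the crescents still have equal areas, so the areas of the strips are bounded. In the chart $(\zeta/r,r)$ the tori are constant. They therefore converge smoothly to tori in the exceptional divisor, away from the singular set of the central fiber.

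By Gromov compactness, a subsequence converges to a broken strip with bubbles in the central fiber. Project this limit to $X$. The components with boundary lie in the exceptional divisor, so they project to holomorphic strips and disks in $V$, with boundary on $\T_\alpha$ and $\T_\beta$. These have nonnegative index in $\mathcal G$. The limit also meets $X-\operatorname{int}\mathcal N$, so it contains a nonconstant sphere in $X$. The domain of every such sphere is a positive multiple of $[\Sigma]$, which has index $2k\ge2$ in $\mathcal G$. Intersecting with the $V_v$ shows that all these domains add up to $\phi$. Hence $\mu(\phi)\ge2$, a contradiction.

\emph{Step 3: $\iota$ is a chain map.} By \eqref{eq:stab}, a strip of index one starting at $\x\times x^+$ has $\mu(\phi)\le1$. So it lies in $\mathcal N$, and projects to a $J_s$-holomorphic strip $u$ in the class $\phi$. If $u$ is constant, the strip is one of the two crescents, and these cancel. Otherwise $\mu(\phi)=1$ and $n_{w'}=0$, and the strip ends at $\y\times x^+$. It is then a nowhere vanishing holomorphic section of $u^*\mathcal L$, with boundary on $\alpha'$ and $\beta'$, and asymptotic to $x^+$ at both ends.

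Trivialize $u^*\mathcal L$ unitarily, keeping the given trivialization near the ends and along the beta side. Along the alpha side, the boundary condition becomes a rotating copy of $\alpha'$. Writing the section as $e^\chi$, the equation becomes $\bar\partial\chi=\omega$, where $\omega$ is the compactly supported term coming from the connection. This is the continuation equation for $(\alpha',\beta')$ in the cylinder $\CC^*$, with Hamiltonian terms that generate rotations. The Floer complex of this pair is $\Z x^+\oplus\Z x^-$ with zero differential, and continuation maps are isomorphisms. So the signed number of sections is $\pm1$.

In fact, each section counts $+1$. The curves $\log\alpha'$ and $\log\beta'$ are graphs over the imaginary axis. So the linearized operator is $\bar\partial$ on a trivial line bundle, with boundary lines that are never real. Such boundary conditions, with the given asymptotics, form a contractible family, over which the Lie framings are constant. The family contains the operator of the constant strip at $x^+$. All its members have index zero, so they are invertible by automatic regularity \cite[Lemma 11.5]{Seidel}. Hence they all have the sign of the constant strip, which is $+1$.

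Thus $u$ has exactly one lift. The linearized operator of the lift is triangular, and its diagonal blocks are the operator of $u$ and the vertical operator. The Lie group structures on the tori are product structures. With product orientations, and with $x^+$ even, the lift has the same sign as $u$. Therefore $\partial(\x\times x^+)=(\partial\x)\times x^+$.

\emph{Step 4: $\iota$ is a quasi-isomorphism.} By completeness, it suffices to check this with $U_1=\dots=U_k=0$. By weak admissibility, the nonnegative domains missing $\ws$ define a partial order on the generators of $\mathcal G$, which filters both complexes. The associated graded complexes count strips with $\phi=0$, and by Step 2 these lie in fibers of $\mathcal N$. For each $\x$, the graded map is the inclusion of $\Z x^+$ into the cone of
\[
\pm U':\Z[[U']]\,x^-\longrightarrow\Z[[U']]\,x^+,
\]
which is a quasi-isomorphism.
\end{proof}

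\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:spheres} and Theorem~\ref{thm:surgery}, it suffices to identify the homology of $\CFm(\alphas,*)$, in each $\spc$ structure $\ux$, with $\HFm(Y_\rs(L),\ux;\Z)$.

Choose a disk in $\Sigma$ containing all the $w_i$. Choose a strongly $\ux$-admissible one-pointed diagram for the same Heegaard splitting of $Y_\rs(L)$, with basepoint $w_1$ and with curves missing this disk. Stabilize it at $w_2,\dots,w_\ell$. By Proposition~\ref{prop:stab}, this does not change its homology as a relatively graded $\Z[[U_1]]$-module. The stabilized diagram has the same handlebodies and the same basepoints as the diagram of $\CFm(\alphas,*)$. So the two are related by isotopies and handleslides in $\Sigma-\ws$; see \cite[Section 2]{JTZ}. We conclude by (O3).
\end{proof}

\section{Beyond the surgery theorem}\label{sec:beyond}

\subsection{Twisted coefficients}

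Let $Y$ and $L$ be arbitrary. Let $G_\alpha$ and $G_*$ be the sublattices of $H_1(\Sigma)$ spanned by the alpha curves and by the curves of the object $*$. Then
\[
H^1(Y_\rs(L))\cong H_2(Y_\rs(L))\cong G_\alpha\cap G_*,
\]
and this is a direct summand of $G_\alpha$. Choose a retraction $\rho$ onto it. Mark a point on each $\alpha_j$, away from the neighborhoods of the model curves. For a domain $\psi$, let $c_j$ be the multiplicity of $\partial\psi$ at the $j$th marked point, and set
\[
\mathfrak a(\psi)=\rho\Bigl(\sum_jc_j[\alpha_j]\Bigr)\in H^1(Y_\rs(L)).
\]
Given a module $\mathcal V$, replace each copy of $\Ring$ in $\mathcal T$ by $\mathcal V[[U_1,\dots,U_\ell]]$, and let each polygon act in addition by the group element $\mathfrak a(\psi)$. This defines $\C^-(\He,\rs;\mathcal V)$. On $\CFm(\alphas,*)$ it gives the twisted complex of \cite[Section 8]{HolDiskTwo}.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
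The function $\mathfrak a$ is additive and vanishes on boundary degenerations. Since (O1) holds for each domain separately, it holds for the twisted maps. The computations of $\Theta$, $v$, $h$ and $E$ involve no alpha curves, so they are unchanged. In Lemma~\ref{lem:nearest}, the nearest point triangles have $\mathfrak a=0$. The proofs of Proposition~\ref{prop:triangle} and Theorem~\ref{thm:surgery} therefore give the required chain homotopy equivalence.

In Proposition~\ref{prop:stab}, the circle $\alpha'$ is null-homologous, so $\mathfrak a(\psi)=\mathfrak a(\phi)$ and $\iota$ remains a quasi-isomorphism. The maps in (O3) and their homotopy inverses are twisted as in \cite[Section 8]{HolDiskTwo}. The removal of basepoints in the proof of Theorem~\ref{thm:main} used no hypothesis on $Y$, so it identifies the homology with $\HFm(Y_\rs(L);\mathcal V)$.
\end{proof}

Taking $\mathcal V$ to be a field with trivial action gives the link surgery formula in every characteristic.

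\subsection{Other versions}

Write $\C^-=\C^-(\He,\rs;\mathcal V)$, and set
\[
\widehat\C=\C^-/U_1\C^-,\qquad\C^\infty=U_1^{-1}\C^-,\qquad\C^+=\C^\infty/\C^-.
\]

\begin{theorem}
The homologies of $\widehat\C$, $\C^\infty$ and $\C^+$ are the groups $\widehat{\mathit{HF}}$, $\mathbf{HF}^\infty$ and $\mathit{HF}^+$ of $Y_\rs(L)$ with coefficients in $\mathcal V$. These isomorphisms are compatible with the long exact sequence relating the minus, infinity and plus versions.
\end{theorem}

\begin{proof}
We have constructed a quasi-isomorphism over $\Z[[U_1]]$ from the one-pointed complex $\CFm(Y_\rs(L);\mathcal V)$ to $\C^-$. Multiplication by $U_1$ is injective on both complexes, and inverting $U_1$ is exact. The claims follow from the five lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M.~Abouzaid and C.~Manolescu, \emph{Canonical orientations in Heegaard Floer theory}, arXiv:2510.20062.

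\bibitem{BK} P.~Biran and M.~Khanevsky, \emph{A Floer--Gysin exact sequence for Lagrangian submanifolds}, Comment. Math. Helv. \textbf{88} (2013).

\bibitem{HRW} J.~Hanselman, J.~Rasmussen and L.~Watson, \emph{Bordered Floer homology for manifolds with torus boundary via immersed curves}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem{JM} S.~Jabuka and T.~E. Mark, \emph{On the Heegaard Floer homology of a surface times a circle}, Adv. Math. \textbf{218} (2008).

\bibitem{JTZ} A.~Juh\'asz, D.~Thurston and I.~Zemke, \emph{Naturality and mapping class groups in Heegaard Floer homology}, Mem. Amer. Math. Soc. \textbf{273} (2021).

\bibitem{LR} A.~S. Levine and D.~Ruberman, \emph{Heegaard Floer invariants in codimension one}, arXiv:1610.03353.

\bibitem{Lipshitz} R.~Lipshitz, \emph{A cylindrical reformulation of Heegaard Floer homology}, Geom. Topol. \textbf{10} (2006).

\bibitem{MO} C.~Manolescu and P.~Ozsv\'ath, \emph{Heegaard Floer homology and integer surgeries on links}, arXiv:1011.1317.

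\bibitem{Nahm} G.~Nahm, \emph{Rational surgery exact triangles in Heegaard Floer homology}, arXiv:2601.06654.

\bibitem{HolDisk} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and topological invariants for closed three-manifolds}, Ann. of Math. \textbf{159} (2004).

\bibitem{HolDiskTwo} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. \textbf{159} (2004).

\bibitem{BrDCov} P.~Ozsv\'ath and Z.~Szab\'o, \emph{On the Heegaard Floer homology of branched double-covers}, Adv. Math. \textbf{194} (2005).

\bibitem{Links} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks, link invariants and the multi-variable Alexander polynomial}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem{IntSurg} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Knot Floer homology and integer surgeries}, Algebr. Geom. Topol. \textbf{8} (2008).

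\bibitem{RatSurg} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Knot Floer homology and rational surgeries}, Algebr. Geom. Topol. \textbf{11} (2011).

\bibitem{Perutz} T.~Perutz, \emph{Hamiltonian handleslides for Heegaard Floer homology}, Proceedings of the G\"okova Geometry-Topology Conference 2007.

\bibitem{SZ} D.~Santoro and H.~Zhou, \emph{On L-space surgeries on two-bridge links}, arXiv:2606.27145.

\bibitem{Sarkar} S.~Sarkar, \emph{Maslov index formulas for Whitney $n$-gons}, J. Symplectic Geom. \textbf{9} (2011).

\bibitem{Seidel} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, Z\"urich, 2008.

\bibitem{ZemkeBordered} I.~Zemke, \emph{Bordered manifolds with torus boundary and the link surgery formula}, arXiv:2109.11520.

\bibitem{Zemke} I.~Zemke, \emph{A general Heegaard Floer surgery formula}, arXiv:2308.15658.

\end{thebibliography}

\end{document}
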